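\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\Lie}{\mathcal L}
\newcommand{\dbar}{\bar\partial}
\newcommand{\trdeg}{\operatorname{trdeg}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The sharp range of algebraic approximation in CR geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected real-algebraic CR submanifold of $\C^N$ has the Nash-Artin approximation property whenever its generic CR orbits have codimension at most two, with no assumption on the other orbits. In particular the property holds for all real-algebraic CR submanifolds of CR codimension at most three. Both bounds are optimal: Mir's conjecture that the property always holds fails in $\C^5$. We also construct two real-algebraic generic submanifolds of $\C^5$ whose germs are holomorphically but not algebraically equivalent. No such pair exists in lower dimension.
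\end{abstract}

\maketitle

\section{Introduction}

By Artin's theorem \cite{A69}, an analytic solution of a polynomial system can be matched to any finite order by an algebraic one. This paper concerns the version of that statement in which the solutions must also satisfy tangential Cauchy-Riemann equations. Following Mir \cite{M12}, a real-algebraic CR submanifold $M\subset\C^N$ is said to have the {\em Nash-Artin approximation property} if the following holds. Whenever $p\in M$, $S'\subset\C^N\times\C^{N'}$ is real-algebraic and $f\colon(\C^N,p)\to\C^{N'}$ is a holomorphic germ with
\begin{equation}\label{e:graph}
{\rm Graph}\,f\cap(M\times\C^{N'})\subset S',
\end{equation}
there is, for each $\ell$, a complex-algebraic germ that satisfies \eqref{e:graph} and has the same $\ell$-jet at $p$ as $f$.

Three integers are attached to a connected $M$: its CR dimension $n$, its CR codimension $d=\dim_\R M-2n$, and the smallest codimension $c$ in $M$ of a local CR orbit. We call $c$ the {\em generic orbit codimension}, since it is attained on a dense open set. One has $0\le c\le d$. The value $c=0$ means that $M$ is minimal somewhere, and $c=d$ means that $M$ is Levi-flat. Our main result is the following.

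\begin{Thm}\label{t:main}
{\rm (i)} Every connected real-algebraic CR submanifold of $\C^N$ of generic orbit codimension $c\le2$ has the Nash-Artin approximation property.

{\rm (ii)} For all integers $n\ge1$ and $3\le c<d$, there is a connected real-algebraic generic submanifold of $\C^{n+d}$ with invariants $(n,d,c)$ that does not have this property.
\end{Thm}

The case $c=0$ is due to Meylan, Mir and Zaitsev \cite{MMZ03a,MMZ03b}. Mir \cite{M12} proved the property for manifolds whose CR orbits all have the same dimension, which includes the case $c=d$, and deduced it for hypersurfaces. It was then conjectured for all real-algebraic CR submanifolds \cite{M14}. Rond \cite{R20} showed that it can fail for a surface with a CR singularity. To our knowledge, no CR counterexample was known, and no general result covered the points where the orbit dimension drops on a nowhere minimal manifold.

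Theorem~\ref{t:main} disproves the conjecture. Together with the Levi-flat case it settles every triple $(n,d,c)$: the property holds for all manifolds with these invariants if and only if $c\le2$ or $c=d$. Since $d\le3$ forces one of these two conditions, we obtain:

\begin{Cor}\label{c:codim}
All real-algebraic CR submanifolds of CR codimension at most three, and in particular all those in $\C^N$ with $N\le4$, have the Nash-Artin approximation property. This fails in CR codimension four in $\C^5$.
\end{Cor}

A closely related question, raised in \cite{BER00} and stated as a conjecture in \cite{BMR02}, is whether holomorphically equivalent germs of real-algebraic submanifolds are algebraically equivalent. Positive answers were given for $c=0$ in \cite{BMR02}, at points in general position in \cite{BRZ01b,LM10}, and for constant orbit dimension in \cite{M12}. The same threshold governs this problem.

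\begin{Thm}\label{t:equiv}
{\rm (i)} Let $M,M'\subset\C^N$ be connected real-algebraic CR submanifolds, where $M$ has $c\le2$ or $d\le3$. If two germs $(M,p)$ and $(M',p')$ are holomorphically equivalent, they are algebraically equivalent.

{\rm (ii)} There are real-algebraic generic submanifolds $M,M'\subset\C^5$ through $0$, with $(n,d,c)=(1,4,3)$, whose germs at $0$ are holomorphically but not algebraically equivalent.
\end{Thm}

Let us describe the proofs. Near a point where the orbit dimension drops, the first integrals of the orbits are in general only meromorphic. An algebraic independence result of \cite{M12}, applied at nearby generic points, shows that the problem is controlled by the field of these first integrals. When $c=2$, they are meromorphic functions along a compact curve in a complex surface, and we analyze them through the intersection form of the curve. In the semi-definite case we need Ueda's pseudoconcavity theorem \cite{U83} for nodal curves. Koike \cite{K17} proved such a theorem for trees whose Ueda class is nonzero on every component. We give a proof that covers all dual graphs. We then conclude by nested approximation, whose use in this subject goes back to \cite{LM10}, combined with a change of variables of the kind used by Fichou, Quarez and Shiota \cite{FQS16}.

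When $c=3$, we construct a vector field on $\C^4$ with rational first integrals for which a linear equation has convergent solutions, all of which restrict to a logarithm on a line. The threshold parallels the one in Hilbert's fourteenth problem, which has a positive answer in transcendence degree two \cite{Z54} but not three \cite{Ku04}. Our vector field resembles the Daigle-Freudenburg derivation \cite{DF99}, and the sequence in Lemma~\ref{l:chain} is a cable in the sense of \cite{FK17}. The additional point needed here is its convergence.

Section~\ref{s:prelim} sets up the field of first integrals, and Section~\ref{s:curve} describes it for $c\le2$. Section~\ref{s:system} contains the approximation argument and Section~\ref{s:example} the examples. The theorems are proved in Section~\ref{s:final}.

\section{Preliminaries}\label{s:prelim}

\subsection{Algebraic power series and nested approximation}
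A real-algebraic submanifold is a real-analytic submanifold contained in a real-algebraic set of the same dimension. We write $\C\{v\}$ for the ring of convergent power series, $\C(\{v\})$ for its fraction field, and $\bar h$ for the series obtained from $h$ by conjugating its coefficients. We use the following form of Popescu's theorem \cite{P86} (see \cite[Theorem 2.2]{M12}).

\begin{Thm}\label{t:popescu}
Consider a system of polynomial equations whose coefficients are real algebraic power series in $(v,Z)$, and a solution $(T(v),Y(v,Z))$ in real formal power series. For every $\ell$ there is a solution $(T^\ell(v),Y^\ell(v,Z))$ in real algebraic power series with the same $\ell$-jet.
\end{Thm}

\subsection{First integrals of the CR orbits}\label{ss:integrals}
Let $M\subset\C^N$ be a connected real-algebraic generic submanifold through $0$ with $n\geq1$ and $d\geq 1$, and let $\M\subset\C^N_Z\times\C^N_\zeta$ be its complexification. A {\em first integral} is a meromorphic germ $h$ at $0$ such that $h(Z)=\tilde h(\zeta)$ on $\M$ for some meromorphic germ $\tilde h$. The first integrals form a field $\K$, spanned over $\C$ by the meromorphic germs that are real on $M$. We define $\K_p$ in the same way at any $p\in M$.

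Call $p$ {\em regular} if its orbit has codimension $c$. At such a point there are algebraic coordinates $(z,w,u')\in\C^n\times\C^{d-c}\times\C^c$ in which $u'$ is real on $M$ and its level sets in $M$ are the CR orbits (\cite[Lemma 3.4.1]{BER96}, \cite[Proposition 3.4]{BRZ01a}). A function that is real and CR is constant on orbits, so $\K_p=\C(\{u'\})$. We shall use the following case of \cite[Proposition 3.7]{M12}, obtained by applying that result to the map $(g,\kappa)$.

\begin{Pro}\label{p:mir}
Let $p$ be regular, and let $g$ and $\kappa=\kappa(u')$ be holomorphic map germs at $p$. Suppose that the components of $g(Z)$ and $\bar g(\zeta)$ satisfy on $\M$ a polynomial relation whose coefficients are polynomials in $\kappa$ and in algebraic holomorphic functions of $(Z,\zeta)$, and do not all vanish on $\M$. Then the components of $g$ are algebraically dependent over $\K_p(z,w)$.
\end{Pro}

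The next lemma carries this information to the origin, which need not be regular.

\begin{Lem}\label{l:integrals}
{\rm (a)} There are algebraic meromorphic germs $u_1,\dots,u_c$ at $0$, real on $M$, such that $du_1\wedge\dots\wedge du_c\not\equiv0$ and
$$\K=\{h:dh\wedge du_1\wedge\dots\wedge du_c=0\}.$$

{\rm (b)} If holomorphic germs $g_1,\dots,g_e$ are algebraically independent over $\K(Z)$, then the $2e$ functions $g_i(Z),\bar g_i(\zeta)$ on $\M$ are algebraically independent over $\K(Z,\zeta)$.
\end{Lem}

\begin{proof}
After a linear change, $Z=(z,\eta)$ and $\zeta=(\chi,\sigma)$ lie in $\C^n\times\C^d$, and both $(z,\zeta)$ and $(Z,\chi)$ are coordinates on $\M$. The fields $\partial/\partial z_j$ of the first system take the form $\sum_\alpha\chi^\alpha L_{j\alpha}$ in the second, where the $L_{j\alpha}$ are algebraic holomorphic vector fields in $Z$ on a fixed polydisc. Thus $\K$ is the common kernel of the $L_{j\alpha}$, and so is $\K_p$ for $p$ near $0$.

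We claim that if meromorphic functions $h_1,\dots,h_m$ on a small polydisc are linearly dependent over some $\K_p$, then they are so over $\K$, with algebraic coefficients if the $h_i$ are algebraic. Indeed, the matrix $(L^Ih_i)$, where $L^I$ runs over all words in the $L_{j\alpha}$, has rank less than $m$. Its kernel over the field of meromorphic (resp.\ algebraic meromorphic) germs at $0$ is nonzero and stable under every $L_{j\alpha}$. The entries of the reduced echelon basis of this kernel are therefore annihilated by every $L_{j\alpha}$, which proves the claim.

Let $\K_a$ be the field of algebraic elements of $\K$. For $p$ regular, any $N-c+1$ of the coordinates $Z_i$ are algebraically dependent over $\K_p$. By the claim, applied to monomials, they are dependent over $\K_a$. Hence $\trdeg_\C\K_a\ge c$. Taking real and imaginary parts on $M$, we find algebraically independent $u_1,\dots,u_c\in\K_a$ that are real on $M$. Being algebraic, they have independent differentials. Every $h\in\K$ satisfies $dh\wedge du_1\wedge\dots\wedge du_c=0$ because $\K_p=\C(\{u'\})$. Conversely this equation implies $L_{j\alpha}h=0$. This proves (a).

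For (b), choose $N-c$ coordinates $Z^\flat$ whose differentials complete those of $u$ to a basis. They form a transcendence basis of $\K(Z)$ over $\K$, and of $\K_p(Z)$ over $\K_p$. A nontrivial relation between $g(Z)$ and $\bar g(\zeta)$ would involve finitely many elements of $\K$, and these are holomorphic at some regular point $p$ close to $0$. By Proposition~\ref{p:mir}, $(Z^\flat,g)$ would be algebraically dependent over $\K_p$. By the claim it would be dependent over $\K$, a contradiction.
\end{proof}

\section{Meromorphic functions along a compact curve}\label{s:curve}

\subsection{Statement of the trichotomy}
The goal of this section is to prove the following result and to apply it to $\K$.

\begin{Pro}\label{p:trichotomy}
Let $F$ be a compact connected curve with simple normal crossings in a smooth complex surface $U$. If its intersection form is negative semi-definite but not definite, assume that $F$ is simply connected. Let $\mathcal K$ be the field of germs of meromorphic functions along $F$. Then one of the following holds.
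\begin{enumerate}
\item[(0)] $\trdeg_\C\mathcal K\le2$.
\item[(1)] There are nonzero holomorphic germs $\varphi$ along $F$ vanishing on $F$, and for each of them $\mathcal K$ has transcendence degree at most one over $\C(\{\varphi\})$.
\item[(2)] $F$ contracts to a point of a normal surface, so that $\mathcal K$ is finite over $\C(\{\varphi_1,\varphi_2\})$ for each system of parameters $\varphi_1,\varphi_2$ at that point.
\end{enumerate}
\end{Pro}

\subsection{Neighborhoods of nodal curves}
The main step is a version of Ueda's dichotomy.

\begin{Pro}\label{p:ueda}
Let $C$ be a compact connected reduced nodal curve in a smooth surface $V$. Assume that $\OO(C)=\exp\mathfrak f$, where $\mathfrak f\in H^1(V,\OO)$ and $\mathfrak f|_C=0$. Then either $C$ is the divisor of a holomorphic function defined near $C$, or $C$ has a fundamental system of strictly pseudoconcave neighborhoods.
\end{Pro}

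\begin{proof}
Suppose first that $\mathfrak f$ vanishes on every thickening $kC$. Then the ideal of $C$ in $kC$ has a global generator $w$, and $\{w=t\}$ is a deformation of $C$ in $V$ over $\C[t]/(t^k)$, nontrivial to first order. The Douady space of $V$ \cite{D66} has one-dimensional tangent space $H^0(C,\OO_C(C))$ at $[C]$, and we have just seen that it contains curvilinear subschemes of every length. It is therefore a smooth curve at $[C]$. Its tangent vector is a nowhere vanishing section of $\OO_C(C)$. Hence the local equations of the universal family can be solved for the parameter, which becomes a holomorphic function with divisor $C$.

From now on, let $\nu\ge1$ be the largest integer with $\mathfrak f|_{\nu C}=0$. Then $\mathfrak f$ comes from a class in $H^1(V,\OO(-\nu C))$ whose image in $H^1(C,\OO_C(-\nu C))\simeq H^1(C,\OO_C)$ is nonzero.

\smallskip
{\sc Step 1: an almost holomorphic fibration.} Take a finite cover $(V_\alpha)$ of a neighborhood of $C$, each node lying in only one $\overline V_\alpha$. We can choose local equations of $C$ with $w_\alpha=w_\beta e^{f_{\alpha\beta}}$, where $(f_{\alpha\beta})$ is a cocycle vanishing to order $\nu$ on $C$. For a partition of unity $(\rho_\beta)$, the expressions $w_\alpha\exp(-\sum_\beta\rho_\beta f_{\alpha\beta})$ define a smooth function $w$. Near a node, $w=xy$ in holomorphic coordinates. Moreover
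$$\dbar w/w=w^\nu\theta,$$
where $\theta$ is a smooth $(0,1)$-form that vanishes near the nodes and represents a nonzero class in $H^1(C,\OO_C)$. By Serre duality there is a section $\omega$ of the dualizing sheaf of $C$ with $\int_C\theta\wedge\omega\ne0$.

Write $\log w=t+i\vartheta$ and $\ell=-t$. The fibers $\Sigma$ of $w$ over small nonzero values are compact connected oriented surfaces. Each consists of {\em necks} $\{xy=w\}$, on which $\theta=0$, and of a {\em thick part}, which converges smoothly to $C$ minus discs. Fix a Hermitian metric on the logarithmic tangent bundle $TV(-\log C)$, equal to $|dx/x|^2+|dy/y|^2$ near the nodes. The fibers then have uniformly bounded geometry, and the necks are flat cylinders of length $O(\ell)$. So the fibers have area $O(\ell)$ and first Laplace eigenvalue at least ${\rm const}\cdot\ell^{-2}$. We denote by $*$ and $\|\cdot\|$ their Hodge star and $L^2$ norm.

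A tensor is {\em of class $O_k$} if each derivative of its coefficients, in logarithmic frames and along logarithmic vector fields, is $O(|w|^k\ell^m)$ for some $m$. Let $T,\Theta$ be smooth logarithmic vector fields lifting $\partial_t,\partial_\vartheta$. We need the following fact.
\begin{itemize}
\item[$(*)$] If a fiberwise $2$-form $\sigma$ of class $O_k$ has integral zero on each fiber, then $\sigma=d{*}d\eta$ fiberwise, for a function $\eta$ of class $O_k$.
\end{itemize}
To see this, normalize $\eta$ to have mean zero. The eigenvalue bound and elliptic estimates on balls of fixed radius control $\eta$ and its derivatives along the fibers. For $Y\in\{T,\Theta\}$ we have $d{*}d(Y\eta)=\Lie_Y\sigma-d((\Lie_Y*)d\eta)$, and the mean of $Y\eta$ is $O(\sup|\eta|)$. Induction on the number of transverse derivatives gives $(*)$.

With $d^c=i(\dbar-\partial)$ we have
$$d^ct=d\vartheta+b,\qquad b=-2\Im(w^\nu\theta).$$
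The tangent planes of the fibers are complex lines up to $O_\nu$. Hence $d^c\eta|_\Sigma=*d\eta+O_{k+\nu}$ for $\eta$ of class $O_k$.

\smallskip
{\sc Step 2: the Levi form.} By $(*)$ there is $\eta_1$ of class $O_\nu$ such that the fiberwise form $B=b|_\Sigma+*d\eta_1$ is closed on each fiber. Put $\beta=b+d^c\eta_1$, so that $\beta|_\Sigma=B+O_{2\nu}$ and $d\beta|_\Sigma=O_{2\nu}$. Let $\Phi=t+\eta_1+\eta_2$, with $\eta_2$ of class $O_{2\nu}$ to be chosen. Modulo $O_{3\nu}$,
$$d\Phi\wedge d^c\Phi\wedge dd^c\Phi=dt\wedge d\vartheta\wedge(d\beta+dd^c\eta_2)+dt\wedge\beta\wedge d\beta+d\eta_1\wedge d\vartheta\wedge d\beta.$$
Contract with $T$ and $\Theta$, restrict to $\Sigma$ and use Cartan's formula. Modulo $O_{3\nu}$, the right side becomes $dt\wedge d\vartheta\wedge(\sigma+d{*}d\eta_2)$, where
$$\sigma=d\beta|_\Sigma-B\wedge\big(\Lie_\Theta B-d(\beta(\Theta))\big)-d\eta_1\wedge\big(\Lie_TB-d(\beta(T))\big)$$
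is of class $O_{2\nu}$. Since $B$ and $\Lie_TB$ are closed on the fibers, Stokes' theorem gives
$$\int_\Sigma\sigma=-I,\qquad I:=\int_\Sigma B\wedge\Lie_\Theta B.$$
By $(*)$ we can choose $\eta_2$ so that $\sigma+d{*}d\eta_2$ is a constant multiple of the area form $dA$ on each fiber. Then
\begin{equation}\label{e:levi}
d\Phi\wedge d^c\Phi\wedge dd^c\Phi=-\frac{I}{{\rm area}\,\Sigma}\,dt\wedge d\vartheta\wedge dA+O_{3\nu}.
\end{equation}

{\sc Step 3: a lower bound for $I$.} Let $h$ be the harmonic part of $b|_\Sigma$. Then $B-h$ is exact and $\|d\eta_1\|\le\|b\|=O(|w|^\nu)$. We first show that
\begin{equation}\label{e:hodge}
\|h\|\ge{\rm const}\cdot|w|^\nu\ell^{-1/2}.
\end{equation}
Near a node, $\omega$ is the restriction of a form $A(x,y)\,dx/x$ with $A$ holomorphic, where $dx/x=-dy/y$. Use this expression on the necks, pull $\omega$ back by local projections on the thick part, and patch. This gives a form $\tilde\omega$ on $\Sigma$ with $\|\tilde\omega\|=O(\ell^{1/2})$, such that $d\tilde\omega$ and $d{*}\tilde\omega$ are $O(|w|)$ and supported in the thick part. By the eigenvalue bound, $\tilde\omega$ is within $O(\ell|w|)$ in $L^2$ of its harmonic part $h'$. Therefore
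$$\int_\Sigma h\wedge h'=\int_\Sigma b\wedge h'=iw^\nu\int_C\theta\wedge\omega+O(\ell|w|^{\nu+1}),$$
and \eqref{e:hodge} follows from the Cauchy-Schwarz inequality.

Changing the lift $\Theta$ changes $\Lie_\Theta B$ by a fiberwise exact form, so it does not affect $I$. On a neck we now take for $\Theta$ the generator of the flow
$$(x,y)\mapsto(e^{i\lambda s}x,e^{i(1-\lambda)s}y),\qquad\lambda=\lambda_0(\log|x|/\log|w|),$$
where $\lambda_0$ is smooth, equal to $0$ near $0$ and to $1$ near $1$. In the coordinate $\log x$ this flow is a shear of rate $O(1/\ell)$. On the thick part we patch the fields $\partial_\vartheta$ taken in local coordinates $(z,w)$, where $z$ is holomorphic and restricts to a coordinate on $C$. These fields differ from one another by $O(|w|)$, and the conformal structure of $\Sigma$ is that of $z$ up to $O(|w|)$. Consequently
$$\Lie_\Theta*=O(1/\ell),\qquad\|\Lie_\Theta b-\nu{*}b\|=O(|w|^{\nu+1}).$$
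The second estimate holds because $\Theta(w^\nu)=i\nu w^\nu$ and $*d\bar z=i\,d\bar z$. The form
$$\Lie_\Theta B=\Lie_\Theta b+*d(\Theta\eta_1)+(\Lie_\Theta*)d\eta_1$$
is closed on $\Sigma$, and $h$ is orthogonal to exact forms. Thus
$$I=\int_\Sigma h\wedge\Lie_\Theta B=\nu\|h\|^2+O(\ell^{-1}|w|^\nu\|h\|).$$
By \eqref{e:hodge}, $I\ge{\rm const}\cdot|w|^{2\nu}/\ell$ for small $w$. So \eqref{e:levi} is a negative volume form near $C$. The sets $C\cup\{\Phi<-R\}$, for large $R$, are the required neighborhoods.
\end{proof}

\subsection{Proof of Proposition~\ref{p:trichotomy}}
Let $F_i$ be the components of $F$. By the Perron-Frobenius theorem, the largest eigenvalue $\lambda$ of $(F_i\cdot F_j)$ has an eigenvector $D=\sum m_iF_i$ with all $m_i>0$. If $\lambda<0$, then (2) holds by Grauert's contraction theorem \cite{G62}.

Suppose $\lambda>0$. Let $g_1,g_2,g_3\in\mathcal K$ have poles bounded by a divisor $P$. A polynomial of degree at most $k$ in the $g_i$ is a section of $\OO(kP)$ near $F$. If the section is nonzero, write its divisor as $\sum z_iF_i+R$, where $R$ contains no $F_i$. Then
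$$\lambda\sum z_im_i+\sum m_i\,R\cdot F_i=kP\cdot D.$$
All terms on the left are nonnegative, so each is $O(k)$. Hence the section vanishes to order $O(k)$ at a fixed smooth point of $F$. These sections thus span a space of dimension $O(k^2)$, while the polynomials form a space of dimension at least $k^3/6$. So the $g_i$ are algebraically dependent, and (0) holds.

Suppose $\lambda=0$, and take the $m_i$ to be integers. Assume first that a nonconstant holomorphic germ $\varphi$ exists along $F$. We may suppose $\varphi|_F=0$. Intersecting its divisor with $D$ shows that no other component of its zero set meets $F$. So $\varphi$ is a proper map from a neighborhood of $F$ onto a disc. For any divisor $P$, the direct image of $\OO(kP)$ is coherent of rank $O(k)$. Counting the monomials of degree at most $k$ in two elements of $\mathcal K$ now gives (1).

Assume finally that all holomorphic germs along $F$ are constant. Shrink $U$ so that it retracts onto $F$. Then $c_1(\OO(D))=0$, so $\OO(D)=\exp\mathfrak f$ with $\mathfrak f\in H^1(U,\OO)$. Since $F$ is simply connected, it is a tree of rational curves, and $\mathfrak f|_F=0$. Put $m=\prod m_i$. In the line bundle $\exp(\mathfrak f/m)$, consider the cyclic cover $\tau^m=s_D$, where $s_D$ is the canonical section of $\OO(D)$. Locally it is $\tau^m=x^ay^b$ with $a,b$ dividing $m$, or $\tau^m=x^a$. Its normalization has only singularities of the form $\tau^k=x'y'$, so on the minimal resolution the divisor of $\tau$ is reduced and nodal.

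A connected component $C$ of this divisor satisfies the hypotheses of Proposition~\ref{p:ueda}. A nonconstant holomorphic function near $C$ would yield one near $F$, by taking symmetric functions over the sheets of the cover. So $C$ has strictly pseudoconcave neighborhoods. By Andreotti's theorem \cite{An63}, the meromorphic functions on a connected pseudoconcave surface form a field of transcendence degree at most two. This gives (0). \qed

\subsection{An application to first integrals}
We return to the setting of Section~\ref{ss:integrals}, with $u=(u_1,\dots,u_c)$ as in Lemma~\ref{l:integrals}.

\begin{Pro}\label{p:tame}
Assume $c\le2$ and let $\kappa=(\kappa_1,\dots,\kappa_m)\in\K^m$. There are $r\in\{0,\dots,c\}$ and holomorphic germs $\varphi_1,\dots,\varphi_r$, vanishing at $0$ and real on $M$, such that $d\varphi_1\wedge\dots\wedge d\varphi_r\not\equiv0$ and
$$\trdeg_\F\F(u,\kappa)\le c-r,\qquad\text{where }\F=\C(\{\varphi\}).$$
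\end{Pro}

\begin{proof}
If $c=0$ then $\K=\C$, so let $c\ge1$. We may assume that $\kappa$ is real on $M$. Choose algebraic coordinates in which $\R^N\subset M$ near $0$. An element $h\in\K$ is then real on $M$ exactly when $h=\bar h$. All constructions below are made compatibly with this conjugation.

The map $u$ is a dominant rational map from a real \'etale neighborhood of $0$ to $(\mathbb P^1)^c$. Apply the flattening theorem \cite[5.2.2]{RG71} to its graph, resolve the target, normalize the source, and restrict to a small ball centered at $0$. We obtain a smooth projective variety $Y$ birational to $(\mathbb P^1)^c$ and a normal proper modification $X$ of the ball, on which $u$ becomes a holomorphic map $X\to Y$ with fibers of pure dimension $N-c$. Let $E\subset X$ be the compact connected fiber over $0$.

Let $x\in X$ have image $y$, and let $\mathcal K_y$ be the field of meromorphic germs of $Y$ at $y$. Complete $u$ to a finite map germ $(X,x)\to(Y,y)\times(\C^{N-c},0)$. The derivations along $\C^{N-c}$ annihilate $\kappa_j$, hence also the coefficients of its monic minimal polynomial. So $\kappa_j$ is algebraic over $\mathcal K_y$ at $x$.

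We now form the branched Riemann domain of $\kappa$ over $Y$, a simple case of the quotients studied in \cite{S56}. Its points are the pairs $(y,\mathfrak a)$, where $\mathfrak a$ is a maximal ideal of $\mathcal K_y[T_1,\dots,T_m]$. The integral closure of $\OO_{Y,y}$ in the residue field of $\mathfrak a$ defines a normal germ, finite over $(Y,y)$, on which the $T_j$ are meromorphic and separate the generic sheets. Each point of a small representative determines such a pair, and distinct points determine distinct pairs. These charts define a normal complex space of dimension $c$, which is Hausdorff by the identity theorem.

Send $x$ to the pair given by the relations of $\kappa$ at $x$. Since $\OO_{X,x}$ is integrally closed, this is a holomorphic map $\pi$ from $X$ to a connected component $\widehat Y$ of that space. It has generic rank $c$, and $u,\kappa$ are pullbacks of meromorphic functions on $\widehat Y$. A holomorphic function near $\pi(E)$ pulls back to a holomorphic germ at $0\in\C^N$, which lies in $\K$ by Lemma~\ref{l:integrals}(a).

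The set $\pi(E)$ is compact, connected and analytic. If it has dimension $c$, then $\widehat Y$ is compact, its function field has transcendence degree $c$, and we take $r=0$. If it is a point, we take $r=c$ and a conjugation-invariant system of parameters at that point.

There remains the case where $c=2$ and $\pi(E)$ is a curve. Replace $\widehat Y$ by an equivariant resolution $U$ in which the preimage of this curve has simple normal crossings, and replace $X$ by the normalized graph of the induced meromorphic map. The new image $F=\pi(E)$ is a point, which is treated as before, or a connected curve with simple normal crossings.

Suppose that the intersection form of $F$ is negative semi-definite but not definite, and let $D>0$ generate its kernel. Shrink $U$ to an invariant neighborhood that retracts onto $F$, and shrink the ball accordingly. The space $X$ is simply connected, because it is normal and contains, as the complement of a proper analytic subset, the ball minus a set of codimension at least two. So $\pi$ lifts to the universal cover $\widetilde U$, and the conjugation lifts compatibly. The image $F'$ of $E$ is a compact connected subcurve of the preimage $\widetilde F$ of $F$, which is connected and simply connected. If $F'=\widetilde F$, then $F'$ is simply connected. Otherwise, the part $D'$ of the pullback of $D$ supported on $F'$ satisfies $D'\cdot F_i'\le0$ for every component $F'_i$, with at least one strict inequality. Pairing with the positive eigenvector of $F'$ shows that $F'$ is negative definite. In either case we replace $(U,F)$ by $(\widetilde U,F')$.

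Proposition~\ref{p:trichotomy} now applies, and its three cases give $r=0,1,2$. The ring of holomorphic germs along $F$ is stable under conjugation. So in cases (1) and (2) we can choose the $\varphi_i$ invariant, that is, real on $M$.
\end{proof}

\section{A nested polynomial system associated to a holomorphic map}\label{s:system}

We keep the setting of Section~\ref{ss:integrals}. The next result involves no restriction on $c$.

\begin{Pro}\label{p:approx}
Assume that the conclusion of Proposition~\ref{p:tame} holds for every finite family $\kappa$ in $\K$. Then every holomorphic germ $f$ at $0$ satisfying \eqref{e:graph} can be approximated to any order by algebraic germs satisfying \eqref{e:graph}.
\end{Pro}

\begin{proof}
Among the components of $f$, choose a transcendence basis $g=(g_1,\dots,g_e)$ of $\K(Z,f)$ over $\K(Z)$. Let $\kappa$ list the elements of $\K$ occurring in algebraic equations for the other components over $\K(Z,g)$. Take $r$, $\varphi$ and $\F\subset\K$ as in Proposition~\ref{p:tame}. The map $u$ has rank $c-r$ on a generic level set of $\varphi$, so $\trdeg_\F\F(u)\ge c-r$. Equality therefore holds, and $\kappa$ is algebraic over $\F(u)$, hence over $\F(Z)$. It follows that $f$ is algebraic over $\F(Z,g)$.

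\smallskip
{\sc Step 1: separating the variables.} Let $v=(v_1,\dots,v_r)$ and $\mathcal R=\C\{v\}[Z,Z',\zeta,\zeta']$. Let $\mathfrak P$ be the prime ideal of elements that vanish on $\M$ after the substitution
$$v=\varphi(Z)=\bar\varphi(\zeta),\qquad Z'=f(Z),\qquad\zeta'=\bar f(\zeta).$$
Let $p_i$ be generators of $\mathfrak P\cap\C\{v\}[Z,Z']$. Their conjugates $\bar p_i(v,\zeta,\zeta')$ generate $\mathfrak P\cap\C\{v\}[\zeta,\zeta']$. Let $m_i$ be generators of $\mathfrak P\cap\C[Z,\zeta]$. We claim that $\mathfrak P$ is a minimal prime of the ideal $J=(p_i,\bar p_i,m_i)$.

Let $\mathfrak Q$ be a prime with $J\subset\mathfrak Q\subset\mathfrak P$. It has the same intersection as $\mathfrak P$ with each of the three subrings above. So the fraction field of $\mathcal R/\mathfrak Q$ is generated by copies of $\F(Z,f)$, $\F(\zeta,\bar f)$ and the function field $\C(Z,\zeta)$ of $\M$. Its transcendence degree over $\F(Z)$ is at most $n+2e$, since $\zeta$ contributes at most $n$, and $Z'$, $\zeta'$ at most $e$ each. For $\mathfrak P$ this degree equals $n+2e$, by Lemma~\ref{l:integrals}(b) and because $\zeta$ contributes exactly $n$ on $\M$. After localization, $\mathcal R/\mathfrak Q\to\mathcal R/\mathfrak P$ is thus a surjection of finitely generated domains of the same dimension over $\F(Z)$. Hence $\mathfrak Q=\mathfrak P$, as claimed.

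The finitely many complexified defining polynomials $\rho$ of $S'$ belong to $\mathfrak P$. By the claim, each satisfies an identity in $\mathcal R$ of the form
\begin{equation}\label{e:certificate}
\Delta\rho^s=\sum a_ip_i+\sum b_i\bar p_i+\sum c_im_i,\qquad\Delta\notin\mathfrak P.
\end{equation}

{\sc Step 2: equations that keep $\varphi$ real.} The ideal of relations of $u$ in $\F[U_1,\dots,U_c]$ has height $r$. It is generated by elements of $\R\{v\}[U]$, because $\varphi$ and $u$ are real on $M$. By the Jacobian criterion, it contains $P=(P_1,\dots,P_r)\in(\R\{v\}[U])^r$ such that $\partial_UP(\varphi,u)$ has rank $r$. Differentiating $P(\varphi,u)=0$ and using the independence of the $du_j$, we get
\begin{equation}\label{e:jac}
\det\partial_vP(\varphi,u)\not\equiv0.
\end{equation}
Multiply $P(v,u(Z))$ by a power of an algebraic common denominator of $u$, so as to obtain a holomorphic map $\widehat P(v,Z)$.

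\smallskip
{\sc Step 3: approximation.} There are convergent power series $k_{il},k_{il}'$ such that
\begin{equation}\label{e:nested}
\begin{aligned}
p_i(v,Z,f(Z))&=\sum_l(v_l-\varphi_l(Z))\,k_{il}(v,Z),\\
\widehat P_i(v,Z)&=\sum_l(v_l-\varphi_l(Z))\,k'_{il}(v,Z).
\end{aligned}
\end{equation}
Let $T(v)$ list the real and imaginary parts, in $\R\{v\}$, of all coefficients of $\Delta,a_i,b_i,c_i,p_i$, together with the coefficients of $P$. Then \eqref{e:certificate} is a system of polynomial equations in $T$. Likewise \eqref{e:nested} is a polynomial system in $T,f,\varphi,k,k'$ with algebraic coefficients. Split everything into real and imaginary parts and apply Theorem~\ref{t:popescu}, allowing all unknowns other than $T$ to depend on $(v,Z)$. We obtain algebraic solutions $T^\ell(v)$, $f_\ell(v,Z)$, $\varphi_\ell(v,Z)$ that agree with the given ones to order $\ell\geq1$.

Since $\partial_v\varphi_\ell(0)=0$, the equation $v=\varphi_\ell(v,Z)$ has an algebraic solution $v=\varphi^\ell(Z)$. Put $f^\ell(Z)=f_\ell(\varphi^\ell(Z),Z)$. Then $\varphi^\ell,f^\ell$ agree with $\varphi,f$ to order $\ell$. Marking by $\ell$ the polynomials built from $T^\ell$, we have
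$$p_i^\ell(\varphi^\ell,Z,f^\ell)=0,\qquad P^\ell(\varphi^\ell,u)=0.$$
As $P^\ell$ is real and $u$ is real on $M$, also $P^\ell(\overline{\varphi^\ell}(\zeta),u(Z))=0$ on $\M$. Subtracting gives
$$A^\ell\cdot(\varphi^\ell(Z)-\overline{\varphi^\ell}(\zeta))=0\quad\text{on }\M,$$
where the holomorphic matrices $A^\ell$ tend to $\partial_v\widehat P(\varphi(Z),Z)$ in the Krull topology. By \eqref{e:jac}, $\varphi^\ell(Z)=\overline{\varphi^\ell}(\zeta)$ on $\M$ for large $\ell$.

Finally, evaluate the identity \eqref{e:certificate} for $T^\ell$ on $\M$, at $v=\varphi^\ell(Z)$, $Z'=f^\ell(Z)$ and $\zeta'=\overline{f^\ell}(\zeta)$. The right side vanishes, while $\Delta^\ell$ is not identically zero for large $\ell$. So every $\rho$ vanishes, and $f^\ell$ satisfies \eqref{e:graph}.
\end{proof}

\section{Real-algebraic CR manifolds associated to the cusp}\label{s:example}

\subsection{A sequence of polynomials}
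Give the variables $y,\alpha,\beta$ the weights $1,2,3$, and set
$$X_0=\partial_y-2y\,\partial_\alpha-3y^2\partial_\beta,\qquad a=y^2+\alpha,\quad b=y^3+\beta,\quad H=b^2-a^3.$$
Then $X_0a=X_0b=0$.

\begin{Lem}\label{l:chain}
There are an integer $j\ge9$, a constant $C$ and real weighted homogeneous polynomials $P_m(y,\alpha,\beta)$ of weight $m\geq0$ with the following properties:
\begin{enumerate}
\item[(i)] $P_0=1$, $P_1=y$ and $X_0P_m=P_{m-1}$ for $m\geq1$;
\item[(ii)] the coefficients of $P_m$ are bounded by $C^m/m!$;
\item[(iii)] for $m\ge2$, only monomials $y^i\alpha^k\beta^l$ with $i<j(k+l)$ occur in $P_m$.
\end{enumerate}
\end{Lem}

\begin{proof}
We shall extend $(1+y)e^{-y}$ from the cusp $(a,b)=(y^2,y^3)$ to $\C^2$ with controlled growth. For $a\ne0$ put $\xi=b/a$ and $\sigma=|H|/|a|^3$. Note that $|\xi|\le2|a|^{1/2}$ when $\sigma\le3$. Consider the plurisubharmonic functions
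\begin{align*}
\Phi_1&=-\Re\xi+12|a^3H|^{1/12}=-\Re\xi+12|a|^{1/2}\sigma^{1/12},\\
\Phi_2&=15|H|^{1/6}=15|a|^{1/2}\sigma^{1/6}.
\end{align*}
We have $\Phi_1>\Phi_2$ where $\sigma=2^{-12}$, and $\Phi_1<\Phi_2$ where $\sigma=1$. Let $\Phi$ be $\Phi_1$ for $\sigma\le2^{-12}$, $\max(\Phi_1,\Phi_2)$ for $2^{-12}\le\sigma\le1$, and $\Phi_2$ elsewhere. Then $\Phi$ is continuous and plurisubharmonic on $\C^2$, and $|\Phi|\le C(|a|^{1/2}+|b|^{1/3})$.

With $\epsilon=|\alpha|^{1/2}+|\beta|^{1/3}$, we have
\begin{equation}\label{e:weight}
\Phi(y^2+\alpha,y^3+\beta)\le-\Re y+C(\epsilon+\epsilon^{1/6}|y|^{5/6}).
\end{equation}
This is clear if $\epsilon/|y|$ is bounded below. If $\epsilon/|y|$ is small, then $|a|$ is comparable to $|y|^2$, $\sigma\le C\epsilon^2/|y|^2$ and $|\xi-y|\le C\epsilon$, and \eqref{e:weight} follows from the formula for $\Phi_1$.

The Taylor series of $(1+y)e^{-y}$ has no linear term, so it equals $E(y^2,y^3)$ for an entire function $E$. Let $\chi_0$ be a compactly supported cutoff equal to $1$ near $0\in\C^2$. Let $\chi$ be a cutoff equal to $1$ for $\sigma\le2^{-13}$ and to $0$ for $\sigma\ge2^{-12}$. Set
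$$\Psi_0=\chi_0E+(1-\chi_0)\,\chi(\sigma)\,(1+\xi)e^{-\xi}.$$
The form $H^{-1}\dbar\Psi_0$ is smooth and $\dbar$-closed, because $E=(1+\xi)e^{-\xi}$ on the cusp minus the origin. Both this form and $\Psi_0$ are bounded by $e^\Phi$ times a polynomial in $|a|+|b|$. By H\"ormander's theorem \cite[Theorem 4.4.2]{H90}, we can solve $\dbar U=H^{-1}\dbar\Psi_0$ so that the entire function $\Psi=\Psi_0-HU$ satisfies
$$\int_{\C^2}|\Psi|^2e^{-2\Phi}(1+|a|+|b|)^{-K}<\infty$$
for some $K$. Moreover $\Psi(y^2,y^3)=(1+y)e^{-y}$.

Put $W=e^y\,\Psi(y^2+\alpha,y^3+\beta)$. Apply the mean value inequality for $\Psi$ on polydiscs of radius $(1+|y|)^{-15}$, and use \eqref{e:weight}. With a larger integer $K$, we obtain
\begin{equation}\label{e:growth}
|W|\le C(1+|y|+\epsilon)^K\exp\big(C(\epsilon+\epsilon^{1/6}|y|^{5/6})\big).
\end{equation}
Let $P_m$ be the weight $m$ component of $W$, with its coefficients replaced by their real parts. Since $X_0W=W$ and $W(y,0,0)=1+y$, property (i) holds, and $P_m(y,0,0)=0$ for $m\ge2$. The Cauchy estimates for \eqref{e:growth} on the polydisc of radii $(m,m^2,m^3)$ give (ii). On the polydisc of radii $(R,R^{-10},R^{-15})$, they bound the coefficient of $y^i\alpha^k\beta^l$ by $CR^{K-i+10k+15l}$. Letting $R\to\infty$, we get (iii) with $j=K+16$.
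\end{proof}

\subsection{A linear equation with only transcendental solutions}
Fix $j$ as in Lemma~\ref{l:chain}. On $\C^4$ with coordinates $w=(x,w_1,w_2,w_3)$, put
$$y=w_1/w_2,\qquad\alpha=w_2^{j+1}w_3,\qquad\beta=w_2^jw_3.$$
Then $(x,y,\alpha,\beta)$ are coordinates on $\{w_2w_3\ne0\}$. The rational vector field $X=X_0-\partial_x$ annihilates $a$, $b$ and $s=x+y$. In the coordinates $(y,a,b,s)$ it is $\partial_y$. Set $G=y/(1+x)$.

\begin{Lem}\label{l:log}
{\rm (a)} There is $f\in\R\{w\}$ with $f(0)=0$ and $X(f+G)=0$.

{\rm (b)} No algebraic $g\in\C\{w\}$ satisfies $X(g+G)=0$.
\end{Lem}

\begin{proof}
Let $F(x)=\log(1+x)$ and
\begin{equation}\label{e:f}
f=F(x)+\sum_{m\ge2}F^{(m)}(x)\,P_m(y,\alpha,\beta).
\end{equation}
By Lemma~\ref{l:chain}(iii), each monomial
$$y^i\alpha^k\beta^l=w_1^i\,w_2^{(j+1)k+jl-i}\,w_3^{k+l}$$
of $P_m$, $m\geq2$, is a monomial in $w$ of degree at least $m/2$. Since $|F^{(m)}|\le2^mm!$ for $|x|\le1/2$, the series converges near $0$ by Lemma~\ref{l:chain}(ii). We have $f+G=\sum_{m\ge0}F^{(m)}(x)P_m$, so $X(f+G)$ telescopes to zero. This proves (a).

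At the points where $w_1=0$ and $w_2w_3\ne0$, the field $X$ equals $\partial_y-\partial_x=w_2\partial_{w_1}-\partial_x$, and $XG=1/(1+x)$. So a holomorphic solution $g$ satisfies
$$w_2\,\partial_{w_1}g-\partial_xg+\frac1{1+x}=0\qquad\text{on }\{w_1=0\}.$$
Setting $w_2=0$, we find $g(x,0,0,0)=g(0)+\log(1+x)$. This proves (b).
\end{proof}

\subsection{Construction of the manifolds}
The function
$$H=2y^3\beta-3y^4\alpha+\beta^2-3y^2\alpha^2-\alpha^3$$
is a polynomial in $w$ divisible by $w_2^{j-3}w_3$. The flow $\Gamma_t$ of $H^2X$ fixes $a,b,s$ and adds $\delta=tH^2$ to $y$. It multiplies $\alpha$ and $\beta$ by
$$A=1-\frac{2y\delta+\delta^2}{\alpha},\qquad B=1-\frac{3y^2\delta+3y\delta^2+\delta^3}{\beta}$$
respectively. Since $j\ge9$, both $A-1$ and $B-1$ are polynomials in $(t,w)$ divisible by $tw_2w_3$. Thus
$$\Gamma_t(w)=\Big(x-\delta,\ (w_1+\delta w_2)\frac AB,\ w_2\frac AB,\ w_3\frac{B^{j+1}}{A^j}\Big)$$
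is a rational map with real coefficients, regular near $(t,w)=(0,0)$. It fixes the points of $\{H=0\}$, and $\Gamma_t(w)=w+O(|t||w|^2)$.

Consider the real rational function
$$\gamma(w)=\frac{\Im\big((1+x)^2+\alpha\big)}{2|1+x|^2},$$
and define, near the origin of $\C_z\times\C^4_w$,
\begin{equation}\label{e:M}
M=\big\{\Im\Gamma_{-i(\Im z)^4}(w)=0\big\},\qquad M'=\big\{\Im\Gamma_{-i(\Im z-\gamma(w))^4}(w)=0\big\}.
\end{equation}
After clearing denominators, each set is given by four real polynomial equations with linear part $\Im w$. So $M$ and $M'$ are real-algebraic generic submanifolds with $n=1$ and $d=4$, whose complex tangent at $0$ is the $z$-axis.

The points of $M$ are the $(z,\Gamma_{i(\Im z)^4}(r))$ with $r\in\R^4$. If $H(r)=0$, the orbit of such a point is a piece of the complex line $\C\times\{r\}$. On the dense open subset $M^\circ=M\cap\{H\ne0\}$, the equations of $M$ read
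\begin{equation}\label{e:tube}
a,b,s\in\R,\qquad\Im y=H^2(\Im z)^4.
\end{equation}
The orbits in $M^\circ$ are the three-dimensional level sets of $(a,b,s)$. Hence $c=3$.

\begin{Lem}\label{l:real}
For all small $t\in\R$ and $r\in\R^4$, the point $w=\Gamma_{it}(r)$ satisfies $\Im f(w)=\gamma(w)$. If $H(r)\ne0$, it also satisfies $\Im G(w)=-\gamma(w)$.
\end{Lem}

\begin{proof}
By continuity we may assume $H(r)\ne0$. The functions $a$, $s$ and $f+G$ are invariant under the flow and real at $r$, so they are real at $w$. Therefore $s=\Re x+\Re y$, $\Im y=-\Im x$ and $\Im\alpha=2\Re y\,\Im x$. Since $G=-1+(1+s)/(1+x)$, we obtain
$$\Im G=-\frac{(1+s)\Im x}{|1+x|^2}=-\frac{(1+\Re x)\Im x+\frac12\Im\alpha}{|1+x|^2}=-\gamma,$$
and then $\Im f=\gamma$.
\end{proof}

\begin{Lem}\label{l:rigid}
The $z$-component $\xi(z,w)$ of any holomorphic automorphism $\Xi$ of $(M,0)$ satisfies $X\xi=0$.
\end{Lem}

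\begin{proof}
The map $\Xi$ sends orbits to orbits. So it preserves $M^\circ$, and also the subset $M^\circ\cap\{\Im z=0\}$ on which the orbits are Levi degenerate. Work near a point of this subset and fix real values of $(a,b,s)$. By \eqref{e:tube}, $\Xi$ induces a local biholomorphism $(\xi(z,y),\eta(z,y))$ of $\C^2$ that preserves $\R^2$ and maps $\{\Im y=k(\Im z)^4\}$ to $\{\Im y=k'(\Im z)^4\}$, for some $k,k'>0$.

Substitute $(z+i\sigma,y+ik\sigma^4)$, with $z,y,\sigma$ real, in the identity $\Im\eta=k'(\Im\xi)^4$, and expand in $\sigma$. The coefficient of $\sigma$ gives $\eta_z=0$. Hence $\xi_z\ne0$ and $\Im\eta$ is even in $\sigma$. The coefficient of $\sigma^7$ then gives $4kk'\xi_z^3\xi_y=0$. So $\xi_y=0$ for all nearby real $(z,y,a,b,s)$, and the lemma follows by analytic continuation.
\end{proof}

\section{Proofs of Theorems~\ref{t:main} and~\ref{t:equiv}}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:main}]
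(i) If $c=d$, the orbits have constant dimension and \cite[Theorem 1.1]{M12} applies. Otherwise $n\ge1$ and $d\geq1$. If $M$ is generic, the result follows from Propositions~\ref{p:tame} and~\ref{p:approx}.

In general, after a linear change of coordinates, $M$ lies near $p$ in an algebraic graph $Z_2=\psi(Z_1)$, and its projection $M_1$ is generic with the same invariants. Apply the generic case to $M_1$ and the map $(\psi,f(\cdot,\psi))$, adding to the equations of $S'$ a nontrivial polynomial equation for each component of $\psi$. These equations have finitely many solutions, so an approximant of high order has first part $\psi$. To its second part, add the Taylor polynomial of $f(Z_1,Z_2)-f(Z_1,\psi(Z_1))$ in the coordinates $(Z_1,Z_2-\psi(Z_1))$. This polynomial vanishes on the graph, and we obtain the required approximation of $f$.

(ii) Take the manifold $M$ of \eqref{e:M}, add variables $w_k'$ with the equations
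$$\Im w_k'=(\Im z)^{4+k},\qquad1\le k\le d-c-1,$$
and form the product with $\C^{n-1}\times\R^{c-3}$. The result $\widetilde M\subset\C^{n+d}$ is generic, of CR dimension $n$ and codimension $d$. Where $H\ne0$, a level set of $a,b,s$ and of the coordinates of $\R^{c-3}$ is the product of $\C^{n-1}$ with the tube over the curve $\sigma\mapsto(\sigma,H^2\sigma^4,\sigma^5,\dots)$. This curve lies in no affine hyperplane, so the level set is minimal. Thus the generic orbit codimension is $c$, and every meromorphic germ that is real on $\widetilde M$ is annihilated by $X$.

Let $S'$ be the real-algebraic set
$$2|1+x|^2\,\Im Z'=\Im\big((1+x)^2+w_2^{j+1}w_3\big).$$
By Lemma~\ref{l:real}, the function $f$ of Lemma~\ref{l:log} satisfies \eqref{e:graph} for $\widetilde M$. If an algebraic germ $g$ did too, then $g+G$ would be real on $\widetilde M$, so $X(g+G)=0$. Setting all variables other than $w$ equal to zero would contradict Lemma~\ref{l:log}(b).
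\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:equiv}]
(i) By Theorem~\ref{t:main} and Corollary~\ref{c:codim}, $M$ has the Nash-Artin approximation property. Let $S\supset M'$ be a real-algebraic set of the same dimension as $M'$. Approximate a given equivalence by algebraic biholomorphisms $f^\ell$ with $f^\ell(M)\subset S$. The complexifications of $M'$ and of each $f^\ell(M)$ are among the finitely many irreducible analytic components at $p'$ of the complexification of $S$. Since $f^\ell(M)$ is tangent to $M'$ to order $\ell$, the two germs coincide for large $\ell$.

(ii) Take $M,M'$ as in \eqref{e:M}. By Lemma~\ref{l:real}, $\Im f=\gamma$ on $M'$. So the biholomorphism $(z,w)\mapsto(z-f(w),w)$ maps $(M',0)$ onto $(M,0)$.

Suppose that $\Theta\colon(M',0)\to(M,0)$ is an algebraic biholomorphism, with $z$-component $\theta$. It preserves the complex tangent at $0$, so $\theta_z(0)\ne0$. Hence the equation $\theta(g(w),w)=0$ defines an algebraic germ $g$ with $g(0)=0$. The function $\xi(z,w)=\theta(z+f(w),w)$ is the $z$-component of an automorphism of $(M,0)$, so $X\xi=0$ by Lemma~\ref{l:rigid}. Applying $X$ to the identity $\xi(g(w)-f(w),w)=0$, we find $\xi_z\cdot X(g-f)=0$. Therefore $X(g+G)=X(f+G)=0$, which contradicts Lemma~\ref{l:log}(b).
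\end{proof}

\begin{Rem}
On the same manifold $M\subset\C^5$, formal solutions cannot always be replaced by convergent ones. (For divergence on real-analytic hypersurfaces, see \cite{KS16}.) Consider the real-algebraic conditions
$$\Im\big((w_2f_1+w_1f_2)\bar w_2\big)=0,\qquad x^2f_2-f_1+x=w_2f_3\qquad\text{on }M.$$
The divergent series $F=\sum_{m\ge1}(m-1)!\,x^m$ is the only formal solution of $x^2F'=F-x$. Define $f_1$ by \eqref{e:f} with this $F$, and put $f_2=F'(x)$. As $f_1-F$ is divisible by $w_2$, we obtain a formal solution $(f_1,f_2,f_3)$. A convergent solution would satisfy $X(f_1+yf_2)=0$. As in Lemma~\ref{l:log}(b), this gives $f_2=\partial_xf_1$ on the $x$-axis. Then $f_1=F$ there, which is impossible.
\end{Rem}

\end{document}
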